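\documentclass[reqno]{amsart}

\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bK}{\bar K}
\newcommand{\bL}{\bar L}
\newcommand{\bF}{\bar F}
\newcommand{\too}{\,\longrightarrow\,}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\HM}{H}
\DeclareMathOperator{\CM}{M}
\DeclareMathOperator{\Inv}{Inv}
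\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pt}{pt}

\begin{document}

\title{Chains of maximal tori and Galois invariance of torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a chain lemma for all reductive groups: over a $p$-special
field of characteristic zero any two maximal tori are joined, up to
conjugation, by a chain in which consecutive tori lie in a subgroup with
all components of type $A_{p-1}$. We deduce that, prime by prime, the
torsors under any linear algebraic group depend only on the absolute
Galois group of the field. In particular, over every field of
characteristic zero a homogeneous space with a birational Galois section
has a zero-cycle of degree one. We also describe the invariants of a
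split reductive group inside those of the normalizer of a maximal torus.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we give a presentation, by generators and relations, of
the set of torsors under a reductive group $G$ over a $p$-special field
of characteristic zero. The generators are classical: every torsor comes
from the normalizer of a maximal torus. We show that all relations come
from subgroups whose simple components are of type $A_{p-1}$.

\smallbreak

More precisely, we prove (see Theorem~\ref{chainThm}) that \emph{any two
maximal tori of $G$ are joined, up to conjugation, by a chain in which
consecutive tori lie in a common subgroup of this kind}. If $G$ is
anisotropic, no conjugation is needed.

\smallbreak

Statements of this type are known as chain lemmas. The first one is
Witt's chain equivalence of diagonal quadratic forms \cite{Wi37}. Rost
proved chain lemmas for algebras of prime degree and for symbols
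\cite{Ro99,Ro02,HaWe09}; the latter is an ingredient of the proof of the
Bloch--Kato conjecture. Biquaternion algebras were treated by Sivatski
\cite{Si12} and by Chapman and Vishne \cite{ChVi13}. Each of these
results concerns one particular algebraic structure. Ours applies to
every reductive group, including division algebras of any degree and all
forms of $E_6$, $E_7$ and $E_8$. It has a topological counterpart in the
decomposition of $BG$ due to Jackowski, McClure and Oliver \cite{JMO92}.

\smallbreak

The main application concerns the dependence of $\HM^1(K,G)$ on the
field $K$. By the norm residue theorem, Milnor $K$-theory modulo $p$ can
be read off the absolute Galois group. By Min\'a\v{c} and Spira
\cite{MiSp96} essentially the same is true of the Witt ring. We prove
such a statement for arbitrary torsors (see Theorem~\ref{GalThm}):
\emph{for every linear algebraic group $G$ over $K$, the set
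$\HM^1(L,G)$, where $L$ runs through the $p$-special extensions of $K$,
is functorial with respect to all continuous homomorphisms of absolute
Galois groups over that of $K$}. These homomorphisms need not come from
embeddings of fields.

\smallbreak

This has consequences over arbitrary fields of characteristic zero.
\emph{A homogeneous space of a connected linear algebraic group has the
same index, over all field extensions, as one finite embedding problem}
(see Theorem~\ref{embThm}). \emph{If the absolute Galois group of its
function field splits over that of the base field, then it has a
zero-cycle of degree one} (see Corollary~\ref{secCor}). The relation
between such sections, the elementary obstruction and zero-cycles was
studied by Esnault and Wittenberg \cite{EsWi10}. Our method works one
prime at a time, so over a general field it gives a zero-cycle of degree
one and not a rational point.

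\smallbreak

A second application concerns the equivariant cycle cohomology of
Guillot \cite{Gu07} and of Gille and Zainoulline \cite{GiZa12}. Its
degree zero part is the group of invariants of $G$-torsors, for which we
obtain a formula of stable elements type (see Corollary~\ref{invCor}).

\smallbreak

Our starting point is the theorem of Karpenko and Merkurjev
\cite[Thm.~6.4]{KaMe06}, extended to equivariant pretheories in
\cite{GiZa12}, by which equivariant classes are rational on every twisted
form. We need only its numerical aspect: the Chern numbers of an
equivariant bundle do not depend on the form. We show that if enough of
them are prime to $p$, then rational points can be joined by chains.
Following an idea of Rost \cite{Ro02}, we compute these numbers at the
fixed points of a finite abelian subgroup.

\smallbreak

Section~2 contains the numerical criterion for the existence of chains.
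In Section~3 we apply it to varieties of subgroups of maximal rank, and
in Section~4 we prove the chain lemma. Section~5 establishes the
functoriality in the Galois group. Section~6 gives the applications to
homogeneous spaces and to invariants. The Chern numbers are computed in
the Appendix.

\medbreak

\begin{ntt}[\bf Notations]
All fields have characteristic zero and $p$ is a prime. We write $\bK$
for an algebraic closure of $K$ and $\Gamma_K$ for the Galois group of
$\bK/K$. The field $K$ is \emph{$p$-special} if $\Gamma_K$ is a
pro-$p$-group. It then contains a primitive $p$-th root of
unity~$\zeta$, and a closed point of degree prime to $p$ on a
$K$-variety is rational. The \emph{index} $\ind(Y)$ of a variety $Y$ is
the greatest common divisor of the degrees of its closed points. We
write $\Ch$ for Chow groups modulo $p$, and $\PP(U)$ for the space of
lines in $U$.

\smallbreak

Reductive groups are connected. Such a group $G$ is \emph{isotropic} if
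it contains a nontrivial split torus. If $G$ is anisotropic, then all
elements of its Lie algebra $\fg$ are semisimple, by the
Jacobson--Morozov theorem. We denote by $G(K)^+$ the subgroup generated
by the unipotent elements of $G(K)$. It acts transitively on the maximal
split tori, see \cite[\S6]{BoTi73}, and it is trivial if $G$ is
anisotropic.

\smallbreak

By the \emph{resolution} of a variety we mean its functorial resolution
of singularities \cite[Thm.~3.36]{Ko07}. It is an isomorphism over the
smooth locus, and it commutes with automorphisms and with field
extensions.
\end{ntt}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Chains of linear subspaces}

This section provides a criterion for the members of a family of linear
subspaces to be connected by chains. The field $K$ is $p$-special.

\begin{dfn}
Let $X$ be a smooth projective $K$-variety and $S\subseteq X(K)$ any
subset. We denote by $I(S)\subseteq\Ch(X)$ the sum of the images of the
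maps $g_*\colon\Ch(Z)\to\Ch(X)$, where $g\colon Z\to X$ runs through the
proper morphisms with $g(Z(K))\subseteq S$.
\end{dfn}

\begin{lem}\label{idealLem}
The group $I(S)$ is a graded ideal. For a morphism $f\colon X'\to X$ of
smooth projective varieties and $S'\subseteq X'(K)$ we have
$$
f_*I(S')\subseteq I(f(S'))\quad\text{and}\quad
f^*I(S)\subseteq I(f^{-1}(S)).
$$
If $1\in I(S)$, then $S=X(K)$.
\end{lem}

\begin{proof}
The first claim is the projection formula, and the claim on $f_*$ is
clear. The claim on $f^*$ holds because refined pull-backs commute with
proper push-forwards \cite[\S8.1]{Fu98}. Suppose $1\in I(S)$ and
$x\in X(K)\setminus S$. Pulling back to $x$ we get
$1\in I(\emptyset)\subseteq\Ch(\pt)$. Hence some scheme without rational
points has a closed point of degree prime to $p$, which is impossible.
\end{proof}

Let $X$ be smooth, projective and geometrically connected of dimension
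$n$. Let $U$ be a vector space of dimension $\nu$, and let $\EE$ be a
subbundle of rank $d\geq1$ of the trivial bundle with fiber $U$. We put
$s_a=c_a(U/\EE)\in\Ch^a(X)$.

\begin{dfn}
The pair $(X,\EE)$ is \emph{chained} if any two points of $X(K)$ are the
ends of a sequence $x_0,\ldots,x_r$ in $X(K)$ with
$\EE_{x_{i-1}}\cap\EE_{x_i}\neq0$ for all $i$.
\end{dfn}

\begin{prop}\label{critProp}
Assume that for every integer $k$ with $d\leq k\leq\nu-d$ there are
integers $a>k-d$ and $b>\nu-k-d$ such that $a+b=n$ and
$\deg(s_as_b)\neq0$ in $\FF_p$. Then $(X,\EE)$ is chained.
\end{prop}

\begin{proof}
Consider the projections $\pi\colon\PP(\EE)\to X$ and
$f\colon\PP(\EE)\to\PP(U)$. We have $\Ch(\PP(U))=\FF_p[h]/(h^\nu)$ and
$\pi_*f^*(h^{d-1+a})=s_a$.

Being joined by a sequence as above is an equivalence relation on
$X(K)$. Let $S$ be one of its classes, and let $C\subseteq\PP(U)(K)$ be
the union of the sets $\PP(\EE_x)(K)$ for $x\in S$. On rational points
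we have $f^{-1}(C)=\pi^{-1}(S)$. So Lemma~\ref{idealLem} gives
$$
\pi_*f^*I(C)\subseteq I(S)\quad\text{and}\quad
f_*\pi^*I(S)\subseteq I(C).
$$
Write $I(C)=(h^{\nu-k})$ with $0\leq k\leq\nu$. Since $I(C)$ contains
the class of $\PP(\EE_x)$ for $x\in S$, we have $k\geq d$.

Suppose $k\leq\nu-d$ and choose $a,b$ as in the statement. As
$d-1+b\geq\nu-k$, we have $s_b\in I(S)$, and therefore
$f_*\pi^*(s_b)\in(h^{\nu-k})$. As $d-1+a\geq k$, it follows that
$$
\deg(s_as_b)=\deg\big(h^{d-1+a}\cdot f_*\pi^*(s_b)\big)=0,
$$
a contradiction. Thus $k>\nu-d$, that is $h^{d-1}\in I(C)$. Then
$1=s_0\in I(S)$ and $S=X(K)$.
\end{proof}

As a first example we recover Rost's chain lemma for algebras of prime
degree, see \cite{Ro02}, and \cite{Ro99} for $p=3$. An element of a
central simple algebra of degree $p$ is a \emph{Kummer element} if its
reduced characteristic polynomial is $t^p-\lambda$ with $\lambda\neq0$.

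\begin{cor}[Rost]\label{KummerCor}
Any two Kummer elements of a central division $K$-algebra $B$ of degree
$p$ are the ends of a sequence of Kummer elements $x_0,\ldots,x_r$ with
$x_{i-1}x_i=\zeta^{\pm1}x_ix_{i-1}$.
\end{cor}

\begin{proof}
Let $U\subset B$ be the space of elements of trace zero, so that
$\nu=p^2-1$. Let $V\subset\PP(B)$ be the variety of lines spanned by
Kummer elements. It is homogeneous under $\PGL_1(B)$, of dimension
$n=p(p-1)$. The spaces
$$
\EE_x=\{y\in U\mid xyx^{-1}=\zeta y\},\qquad x\in V,
$$
have dimension $d=p$. Let $X$ be the resolution of the closure of the
graph of $x\mapsto\EE_x$ in $\PP(B)\times\Gr(p,U)$. The points of
$X\setminus V$ lie over nilpotent lines. Hence $X(K)=V(K)$.

Let $p\leq k\leq p^2-p-1$; there is no such $k$ if $p=2$. Put
$j=\lfloor k/p\rfloor$, $a=jp$ and $b=n-a$. Then $1\leq j\leq p-2$, and
$a,b$ satisfy the inequalities of Proposition~\ref{critProp}. By
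Lemma~\ref{KummerChern} we have $\deg(s_as_b)\neq0$. So $(X,\EE)$ is
chained. Finally, a nonzero $y\in\EE_x$ is invertible and conjugate to
$\zeta y$, so it is a Kummer element.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Subgroups of maximal rank}\label{rankSect}

Here we construct a chained family of subalgebras of $\fg$. Throughout
the section $p$ is odd, and $G$ is an absolutely simple adjoint group
over $K$ with absolute root system~$\Phi$.

\smallbreak

In each row of the following table, the closed subsystems
$\Psi\subset\Phi$ of the given type form one orbit under the Weyl group.
We denote their number by $e$. Observe that $e$ is prime to $p$. We
denote by $d$ the dimension of the reductive subgroup of maximal rank
with root system $\Psi$, and we put $n=\dim G-d$.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c}
\Phi & p & \Psi & e & d & n\\ \hline
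A_{p^j-1},\ j\geq2 & p & (A_{p^{j-1}-1})^p &
  \frac{(p^j)!}{p!\,((p^{j-1})!)^p} & p^{2j-1}-1 & (p-1)p^{2j-1}\\
G_2 & 3 & A_2 & 1 & 8 & 6\\
D_4 & 3 & A_2 & 16 & 10 & 18\\
F_4 & 3 & A_2\times\tilde A_2 & 16 & 16 & 36\\
E_6 & 3 & (A_2)^3 & 40 & 24 & 54\\
E_8 & 3 & E_6\times A_2 & 1120 & 86 & 162\\
E_8 & 5 & (A_4)^2 & 12096 & 48 & 200
\end{array}
\end{equation}

\begin{lem}\label{listLem}
If $K$ is $p$-special and $G$ has an anisotropic maximal torus, then
$\Phi$ is of type $A_{p-1}$ or $(\Phi,p)$ occurs in \eqref{table}.
\end{lem}

\begin{proof}
The Galois action gives a $p$-subgroup of $\Aut(\Phi)$ without nonzero
fixed vectors. So $p$ divides $|\Aut(\Phi)|$ and $p-1$ divides the rank.
This settles the exceptional types. For the classical types, apart from
$D_4$ with $p=3$, the subgroup is conjugate to a group of permutations
of the standard coordinates. In types $B$, $C$, $D$ such a group fixes
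a nonzero vector. In type $A_r$ it has to be transitive, so $r+1$ is a
power of $p$.
\end{proof}

\begin{ntt}[\bf The variety $X$]\label{defX}
Let $(\Phi,p)$ be as in \eqref{table} and let $K$ be arbitrary. Let
$V\subset\Gr(d,\fg)$ be the variety of Lie algebras of reductive
subgroups of maximal rank with root system of type $\Psi$. It is defined
over $K$ and homogeneous under $G$. Its tangent space at $\fh$ is
$\fg/\fh$, so $\dim V=n$. Let $X$ be the resolution of the closure of
$V$, and let $\EE\subset\fg$ be the pull-back of the tautological
bundle. We regard $V$ as an open subvariety of $X$, and write $H_v$ for
the subgroup given by $v\in V(K)$.

If $K$ is $p$-special, then every maximal torus of $G$ lies in $H_v$ for
some $v\in V(K)$. Indeed, the pro-$p$-group $\Gamma_K$ fixes one of the
$e$ subsystems.
\end{ntt}

The next lemma controls the boundary $X\setminus V$.

\begin{lem}\label{boundLem}
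Let $K$ be arbitrary and $v\in X(K)$. If $\EE_v$ contains a semisimple
element $x$ with anisotropic centralizer $Z_G(x)$, then $v\in V(K)$.
\end{lem}

\begin{proof}
The total space of $\EE$ is smooth and irreducible. The pairs consisting
of a point of $V$ and a regular semisimple element form a dense open
subset of it. So $(v,x)$ extends to a $K[[t]]$-point
$(\tilde v,\tilde x)$ whose generic point lies in this subset. Let $\fa$
be the centralizer of $\tilde x$ in $\fg\otimes K[[t]]$. It is a direct
summand, and its generic fiber is a Cartan subalgebra contained in the
generic fiber of $\EE_{\tilde v}$. Hence $\fa\subseteq\EE_{\tilde v}$.

The special fiber $\fa_0$ is abelian of dimension $\rk G$ and commutes
with $x$. Since $Z_G(x)$ is anisotropic, $\fa_0$ consists of semisimple
elements. So it is a Cartan subalgebra, too. Thus $\fa$ is a
$K[[t]]$-point of the variety of Cartan subalgebras, which is
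homogeneous under $G$. After conjugating by an element of $G(\bK[[t]])$
we may assume that $\fa$ is constant. Then $\EE_{\tilde v}$ is the sum
of $\fa$ and of some root spaces, so it is constant as well. Its generic
fiber belongs to $V$, and hence so does its special fiber.
\end{proof}

\begin{prop}\label{chainedProp}
If $K$ is $p$-special, then $(X,\EE)$ is chained.
\end{prop}

\begin{proof}
We apply Proposition~\ref{critProp} with $U=\fg$ and $\nu=n+d$. For
$d\leq k\leq n$ we need an integer $a$ with $k-d<a<k$ and
$\deg(s_as_{n-a})\neq0$. For $G_2$ there is no such $k$. In the other
cases, by Proposition~\ref{ChernProp}, the integers $a$ with
$\deg(s_as_{n-a})\neq0$ include $0$ and $n$, and consecutive ones differ
by at most $n/p$. The table shows that $n/p<d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The chain lemma}

We now prove the chain lemma for maximal tori. The prime $p$ is again
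arbitrary.

\begin{dfn}
A reductive $K$-subgroup $H$ of a reductive group $G$ is
\emph{elementary} if it has maximal rank and all irreducible components
of its absolute root system are of type $A_{p-1}$. Maximal tori count as
elementary. Two maximal tori of $G$ are \emph{adjacent} if they lie in a
common elementary subgroup.
\end{dfn}

\begin{thm}\label{chainThm}
Let $G$ be a reductive group over a $p$-special field $K$, and let $T$,
$T'$ be maximal tori of $G$. Then there are $g\in G(K)^+$ and maximal
tori
$$
T=T_0,\ T_1,\ \ldots,\ T_r=gT'g^{-1}
$$
of $G$ such that $T_{i-1}$ and $T_i$ are adjacent for all $i$.
\end{thm}

\begin{proof}
Consider the equivalence relation on maximal tori generated by adjacency
and by conjugation under $G(K)^+$. Conjugation preserves adjacency, so
we have to show that there is only one class. We use induction on
$\dim G$, for all $p$-special fields at once.

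Passing to the adjoint group changes neither the reductive subgroups of
maximal rank nor the unipotent elements. An adjoint group is a product
of Weil restrictions of absolutely simple groups over $p$-special
fields, and the factors can be treated one at a time. So we may assume
that $G$ is absolutely simple and adjoint, and not of type $A_{p-1}$.

By induction, all maximal tori of a proper reductive subgroup $H$ of
maximal rank lie in one class. We denote it by $[H]$. For a nonzero
semisimple $x\in\fg$ we put $[x]=[Z_G(x)]$. If $x$ lies in the Lie
algebra of $H$, then it lies in the Lie algebra of a maximal torus of
$H$, so $[x]=[H]$.

\smallbreak

\emph{Step 1: isotropic tori.} Let $T$ contain a split torus $S\neq1$,
and let $S_0\supseteq S$ be a maximal split torus of $G$. Then
$[T]=[Z_G(S)]=[Z_G(S_0)]$. The tori $S_0$ are conjugate under $G(K)^+$.
So the isotropic maximal tori, if there are any, lie in one class, which
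we call $\II$. If $[H]$ is not this class, then $H$ is anisotropic.

\smallbreak

\emph{Step 2: $p$ odd.} By Step~1 and Lemma~\ref{listLem} we may assume
that $(\Phi,p)$ occurs in \eqref{table}. By \ref{defX} it suffices to
show that $[H_v]=[H_{v'}]$ for $v,v'\in V(K)$. We may assume
$[H_v]\neq\II$. Proposition~\ref{chainedProp} gives points
$v=v_0,\ldots,v_r=v'$ of $X(K)$ and nonzero elements
$x_i\in\EE_{v_{i-1}}\cap\EE_{v_i}$.

Suppose that $v_{i-1}\in V(K)$ and $[H_{v_{i-1}}]=[H_v]$. Then
$H_{v_{i-1}}$ is anisotropic. So $x_i$ is semisimple and
$[x_i]=[H_v]\neq\II$. Hence $Z_G(x_i)$ is anisotropic, and
$v_i\in V(K)$ by Lemma~\ref{boundLem}. Moreover
$[H_{v_i}]=[x_i]=[H_v]$. The claim follows by induction on $i$.

\smallbreak

\emph{Step 3: $p=2$.} For an involution $s\in G(K)$ put
$[s]=[Z_G(s)^\circ]$. Every maximal torus contains a rational
involution, because $\Gamma_K$ is a pro-$2$-group. So it suffices to
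show that $[s]=[s']$ for any two distinct involutions. This is clear if
$\fg^s\cap\fg^{s'}$ contains a nonzero semisimple element.

Assume first that $s$ and $s'$ commute. Then $\fg^s\cap\fg^{s'}$ is the
Lie algebra of a reductive group, so it suffices to see that it is
nonzero. Otherwise $\fg=\fg^s\oplus\fg^{s'}\oplus\fg^{ss'}$, and on each
summand one of the involutions acts as $-1$. The summands are then
abelian, so they are Cartan subalgebras and $\dim G=3\rk G$. This forces
type $A_1$, which we have excluded.

In general put $g=ss'$. Both $s$ and $s'$ invert $g$. Suppose that the
unipotent part $g_u$ is nontrivial. Then $s$ and $s'$ normalize the
proper parabolic $K$-subgroup attached to the nilpotent line
$K\log g_u$, and so they belong to it. Each of them lies in a Levi
$K$-subgroup, and so centralizes a nontrivial split torus. Thus
$[s]=\II=[s']$.

Suppose that $g$ is semisimple, and put $C=Z_G(g)^\circ$. The
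involutions $s$ and $s'$ act in the same way on $C$, and
$\fg^s\cap\fg^{s'}$ is the Lie algebra of the reductive group
$(C^s)^\circ$. If this group is nontrivial, we are done. Otherwise $C$
is a maximal torus inverted by $s$ and $s'$. An involution
$s''\in C(K)$ then commutes with both, and $[s]=[s'']=[s']$.
\end{proof}

\begin{ex}[Division algebras]
Let $B$ be a central division algebra of degree $p^j$, $j\geq1$, over a
$p$-special field, and let $G=\GL_1(B)$. Then $G(K)^+=1$, and the
reductive subgroups of maximal rank are the centralizers of subfields.
So any two maximal subfields of $B$ are joined by a chain of maximal
subfields in which consecutive members have a common subfield of degree
$p^{j-1}$.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Torsors and Galois groups}\label{GalSect}

In this section we use the chain lemma to transport torsors along
homomorphisms of Galois groups.

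\smallbreak

Let $K$ be any field. Let $L$ and $F$ be extensions of $K$, with
algebraic closures containing $\bK$. A continuous homomorphism
$\varphi\colon\Gamma_F\to\Gamma_L$ is \emph{over $\Gamma_K$} if
$\varphi(\sigma)$ and $\sigma$ agree on $\bK$ for all $\sigma$. We fix
such a $\varphi$. Up to Theorem~\ref{GalThm} we assume that $L$ is
$p$-special, and we write $\Gamma=\Gamma_L$.

\begin{dfn}
A \emph{$\Gamma$-group} is a linear algebraic group $G$ over $\bK$ with
a semilinear action of $\Gamma$ on the Hopf algebra $\bK[G]$ such that
all stabilizers are open.
\end{dfn}

Then $\Gamma$ acts on $G(\bL)$ and preserves $G(\bK)$. The group
$\Gamma_F$ acts on $\bK[G]$ through $\varphi$, and hence on $G(\bF)$.
Galois descent gives an $L$-group $G_L$ and an $F$-group $G_F$. A
continuous cocycle $z\colon\Gamma\to G(\bK)$ will be called
\emph{constant}. It defines a twisted $\Gamma$-group ${}_zG$ and classes
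$$
[z]\in\HM^1(L,G_L),\qquad[z\varphi]\in\HM^1(F,G_F).
$$
Our aim is to show that the first class determines the second.

\begin{ntt}[\bf Frames]
Let $P$ be a right $G_L$-torsor and $G'=\Aut(P)$. A \emph{frame} of $P$
is a $G(\bK)$-orbit $O$ in $P(\bL)$. The groups $\Gamma$ and $G'(\bL)$
act on the set of frames. A frame fixed by $\Gamma$ is called
\emph{rational}. A point $y$ of a rational frame $O$ gives a constant
cocycle $z$ by $\sigma(y)=yz_\sigma$. This cocycle represents $P$, and
the class $\varphi^*(O):=[z\varphi]$ depends only on $O$.

Any point of a frame $O$ identifies $G'_{\bL}$ with $G_{\bL}$. This
gives a $\bK$-structure on $G'_{\bL}$ which depends only on $O$. Its
group of $\bK$-points is the stabilizer of $O$. We say that $O$ is
\emph{adapted} to an $L$-subgroup $H\subseteq G'$ if $H_{\bL}$ is
defined over $\bK$ for this structure. Two $\bK$-subgroups which are
conjugate over $\bL$ are conjugate over $\bK$, since the transporter is
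a $\bK$-variety. Hence the frames adapted to $H$, if there are any, form
one $\Gamma$-stable orbit of $N_{G'}(H)(\bL)$.
\end{ntt}

The following lemma is a variant of the reduction to finite subgroups
due to Chernousov, P.~Gille and Reichstein \cite{CGR08} and to Lucchini
Arteche \cite{LA17}.

\begin{lem}\label{frameLem}
Let $H\subseteq G'$ be an $L$-subgroup. Every $\Gamma$-stable
$H(\bL)$-orbit $\Sigma$ of frames adapted to $H$ contains a rational
frame. In particular, if some frame is adapted to $H$, then some
rational frame is adapted to $H$.
\end{lem}

\begin{proof}
The second claim is the first one applied to the normalizer of $H$. We
prove the first by induction on $\dim H$. The stabilizer of
$O\in\Sigma$ meets all components of $H_{\bL}$, so we may assume that
$H$ is connected. We may also assume $H\neq1$. Let $T$ be a maximal
$L$-torus of $H$.

Suppose that $T$ is not normal in $H$. By the conjugacy of maximal tori
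over $\bK$ and over $\bL$, the frames in $\Sigma$ adapted to $T$ form
one $\Gamma$-stable orbit of $N_H(T)(\bL)$. They are adapted to
$N_H(T)$, and induction applies.

If $T$ is normal, then $H$ is nilpotent. So its derived group $H'$ has
smaller dimension. The commutative group $C=(H/H')(\bL)$ acts
transitively on $H'(\bL)\backslash\Sigma$. All points have the same
stabilizer $C_0$, which is therefore $\Gamma$-stable. It is the group of
$\bK$-points of a $\bK$-form of $(H/H')_{\bL}$. Thus $C/C_0$ is a
product of copies of $\bL^\times/\bK^\times$ and $\bL/\bK$. It is
uniquely divisible, and so $\HM^1(\Gamma,C/C_0)=0$. Hence $\Sigma$
contains a $\Gamma$-stable $H'(\bL)$-orbit, and induction applies again.
\end{proof}

\begin{lem}\label{torusLem}
If $G$ is reductive, then every rational frame is adapted to some
maximal $L$-torus of $G'$.
\end{lem}

\begin{proof}
After twisting, we have to show that a reductive $\Gamma$-group $G$ has
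a $\Gamma$-stable maximal torus. The kernel of $\Gamma\to\Gamma_K$ acts
on $G$ through a finite $p$-group $R$ of algebraic automorphisms. We use
induction on $|R|$. If $R=1$, then $G$ descends to the fixed field of
$\Gamma$ in $\bK$ and has a maximal torus over that field.

Otherwise, as $\Gamma$ is a pro-$p$-group, some $s\in R$ of order $p$
commutes with the action of $\Gamma$. The $\Gamma$-group $(G^s)^\circ$
is reductive, and the centralizer in $G$ of any of its maximal tori is a
maximal torus of $G$, see \cite[Thm.~1.8]{DiMi94}. By induction
$(G^s)^\circ$ has a $\Gamma$-stable maximal torus.
\end{proof}

\begin{dfn}
A linear algebraic group $G$ over $\bK$ is \emph{good} if the following
holds for all $(L,F,\varphi)$ as above and all structures of a
$\Gamma$-group on $G$: if $z$ is a constant cocycle with $[z]=1$, then
$[z\varphi]=1$.
\end{dfn}

Equivalently, $\varphi^*(O)=1$ for all rational frames $O=gG(\bK)$ of
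the trivial torsor. In Lemma~\ref{compareLem} and
Proposition~\ref{goodProp} we consider only this torsor, so $G'=G_L$.

\begin{lem}\label{devLem}
A group $G$ is good if the simply connected covers of the simple
components of $G^\circ/R_u(G^\circ)$ are good.
\end{lem}

\begin{proof}
Let $z_\sigma=g^{-1}\sigma(g)$ be constant, with $g\in G(\bL)$. The
frame $gG(\bK)$ meets $G^\circ(\bL)$, so we may assume that $G$ is
connected. Unipotent $F$-groups have trivial $\HM^1$, so we may assume
that $G$ is reductive.

Let $\tilde G\to G$ be an isogeny of $\Gamma$-groups and let $\tilde g$
lift $g$. The cocycle $\tilde g^{-1}\sigma(\tilde g)$ is constant,
because all preimages of $\bK$-points are $\bK$-points. So it suffices
to treat tori and semisimple simply connected groups. The latter are
products of simple groups permuted by $\Gamma$. For them the claim
follows from the hypothesis and Shapiro's lemma.

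Let $G$ be a torus, and let $m\geq1$ annihilate $\HM^1(F,G_F)$. Write
$g=u^m$. The cocycle $z'_\sigma=u^{-1}\sigma(u)$ is constant, and
$[z\varphi]=[z'\varphi]^m=1$.
\end{proof}

\begin{lem}\label{compareLem}
Let $O_1$, $O_2$ be rational frames adapted to $H\subseteq G_L$. Assume
that the normalizer of $H$, with the $\bK$-structure given by $O_1$, is
good. Then $\varphi^*(O_1)=\varphi^*(O_2)$.
\end{lem}

\begin{proof}
Choose $g_1\in O_1$, with cocycle $z_1$, and let $N\subseteq G$ be the
normalizer of $g_1^{-1}Hg_1$. It is a $\Gamma$-subgroup of ${}_{z_1}G$.
The frames adapted to $H$ form one orbit of its normalizer, so
$g_2=g_1u\in O_2$ for some $u\in N(\bL)$. Let $z_2$ be the cocycle of
$g_2$. Then
$$
u^{-1}\cdot z_{1,\sigma}\,\sigma(u)\,z_{1,\sigma}^{-1}
 =z_{2,\sigma}\,z_{1,\sigma}^{-1}.
$$
So $z_2z_1^{-1}$ is a constant cocycle of $N$ which is trivial over $L$.
As $N$ is good, the same equation with $z_i\varphi$ in place of $z_i$
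has a solution $u'\in N(\bF)$. This means that
$[z_1\varphi]=[z_2\varphi]$.
\end{proof}

\begin{prop}\label{goodProp}
Every linear algebraic group over $\bK$ is good.
\end{prop}

\begin{proof}
By Lemma~\ref{devLem} we may assume that $G$ is simple and simply
connected. Let $T$ be a maximal torus of $G_L$. By Lemma~\ref{frameLem}
there is a rational frame $O$ adapted to $T$. The normalizer of $T$ is
good by Lemma~\ref{devLem}. So by Lemma~\ref{compareLem} the class
$$
\kappa(T):=\varphi^*(O)\in\HM^1(F,G_F)
$$
depends only on $T$. By Lemma~\ref{torusLem} every class
$\varphi^*(O)$, including the trivial class $\varphi^*(G(\bK))$, is of
this form. So we have to show that $\kappa$ is constant. It is invariant
under conjugation by $g\in G_L(L)$, since $O$ and $gO$ give the same
cocycles.

\smallbreak

Assume first that $G$ is of type $A_{p-1}$. As $L$ is $p$-special,
$G_L=\SL_1(B)$ for an algebra $B$ of degree $p$, and every maximal torus
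is the centralizer $T_x$ of a Kummer element $x$. Let $x,y$ be Kummer
elements with $xy=\zeta^{\pm1}yx$. Let $J\subset G_L$ be the preimage of
the subgroup $(\zz/p)^2$ of $\PGL_1(B)$ which they generate. Over $\bL$
it is conjugate to the standard subgroup of this kind, which is defined
over $\bK$. So some rational frame is adapted to $J$. This frame is
adapted to $T_x$ and $T_y$, since they are centralizers of elements of
$J(\bL)$. Hence $\kappa(T_x)=\kappa(T_y)$.

If $B$ is a division algebra, we conclude by Corollary~\ref{KummerCor}.
If $B$ is split, we identify it with $\mathrm{End}_L(L[x])$ and take for
$y$ the automorphism $x\mapsto\zeta x$ of $L[x]$. Then $T_y$ is split,
and all split maximal tori are conjugate. Thus $G$ is good.

\smallbreak

Now let $G$ be arbitrary, and let $T_1,T_2$ lie in an elementary
subgroup $H$. A frame adapted to $T_i$ is adapted to $H$, because
$H_{\bL}$ is generated by $T_i$ and root subgroups. The normalizer of
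$H$ has identity component $H$. So it is good, by the previous case and
Lemma~\ref{devLem}. Lemma~\ref{compareLem} gives
$\kappa(T_1)=\kappa(T_2)$. By Theorem~\ref{chainThm}, $\kappa$ is
constant.
\end{proof}

We now drop the assumption on $L$ and state the main result of the
section.

\begin{thm}\label{GalThm}
Let $G$ be a linear algebraic group over $K$. Let $L$, $F$ be extensions
of $K$, and let $\varphi\colon\Gamma_F\to\Gamma_L$ be a homomorphism
over $\Gamma_K$.
\begin{itemize}
\item[(i)] If $L$ is $p$-special, there is a unique map
$$
\varphi^*\colon\HM^1(L,G)\too\HM^1(F,G)
$$
such that $\varphi^*[z]=[z\varphi]$ for all cocycles $z$ with values in
$G(\bK)$. It is functorial in $G$ and in $\varphi$. In particular, it is
bijective if $\varphi$ is an isomorphism.

\smallbreak

\item[(ii)] Let $L$ be arbitrary, and let $z,z'$ be cocycles with values
in $G(\bK)$ such that $[z]=[z']$ in $\HM^1(L,G)$. Then $z\varphi$ and
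$z'\varphi$ become cohomologous over a family of finite extensions of
$F$ whose degrees have greatest common divisor one.
\end{itemize}
\end{thm}

\begin{proof}
(i) Lemma~\ref{frameLem} with $H=G'$ shows that every torsor has a
rational frame. So every class contains a constant cocycle. If
$[z]=[z']$, then $z'z^{-1}$ is a constant cocycle of ${}_zG$ which is
trivial over $L$. Proposition~\ref{goodProp} gives
$[z\varphi]=[z'\varphi]$. Functoriality follows from uniqueness.

(ii) For each $p$, the map $\varphi$ sends a Sylow $p$-subgroup of
$\Gamma_F$ into a Sylow $p$-subgroup of $\Gamma_L$. Apply (i) to their
fixed fields.
\end{proof}

\begin{ex}
Let $K=\bar{\mathbb Q}$, so that the condition on $\varphi$ is empty.
Any isomorphism between the absolute Galois groups of two $p$-special
fields containing $\bar{\mathbb Q}$ induces a bijection between the
isomorphism classes of groups of type $E_8$ over these fields. The same
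holds for every other Dynkin type.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Homogeneous spaces and invariants}

We apply the preceding results first to indexes of homogeneous spaces
and then to invariants with values in a cycle module. The field $K$ is
arbitrary.

\begin{thm}\label{indThm}
Let $Y$ be a homogeneous space of a linear algebraic group $G$ over $K$,
and let $\varphi\colon\Gamma_F\to\Gamma_L$ be a homomorphism over
$\Gamma_K$. Then $\ind(Y_F)$ divides $\ind(Y_L)$. If $L$ is $p$-special
and $Y(L)\neq\emptyset$, then $Y(F)\neq\emptyset$.
\end{thm}

\begin{proof}
Let $L$ be $p$-special, and let $y\in Y(L)$ have stabilizer
$H\subseteq G_L$. The frames $gG(\bK)$ with $g^{-1}y\in Y(\bK)$ form a
$\Gamma_L$-stable $H(\bL)$-orbit, and they are adapted to $H$. By
Lemma~\ref{frameLem} one of them is rational. For this frame put
$y_0=g^{-1}y$ and $z_\sigma=g^{-1}\sigma(g)$. Then
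$z_\sigma\sigma(y_0)=y_0$. By Proposition~\ref{goodProp} there is
$g'\in G(\bF)$ with $z_{\varphi(\tau)}=g'^{-1}\tau(g')$ for all
$\tau\in\Gamma_F$. Since $\tau$ and $\varphi(\tau)$ agree on $Y(\bK)$,
the point $g'y_0$ is fixed by $\Gamma_F$.

In general fix $p$, and choose Sylow $p$-subgroups
$\Gamma_1\subseteq\Gamma_F$ and $\Gamma_2\subseteq\Gamma_L$ with
$\varphi(\Gamma_1)\subseteq\Gamma_2$. Let $p^a$ be the $p$-part of
$\ind(Y_L)$. Then $Y$ has a point over the fixed field of an open
subgroup $\Gamma_2'\subseteq\Gamma_2$ of index at most $p^a$. By the
first part it has a point over the fixed field of
$\Gamma_1\cap\varphi^{-1}(\Gamma_2')$. This subgroup has index at most
$p^a$ in $\Gamma_1$. So the $p$-part of $\ind(Y_F)$ divides $p^a$.
\end{proof}

Taking $F=K$ and $L=K(Y)$ we obtain

\begin{cor}\label{secCor}
Let $Y$ be a homogeneous space of a connected linear algebraic group
over $K$. If the projection $\Gamma_{K(Y)}\to\Gamma_K$ has a section,
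then $Y$ has a zero-cycle of degree one.
\end{cor}

\begin{rem}
If $K$ has cohomological dimension one, a section exists for every
geometrically integral variety. So the corollary fails for curves of
genus one over $\CC(t)$. It also fails for del Pezzo surfaces, by the
examples of Colliot-Th\'el\`ene and Madore \cite{CTMa04}.
\end{rem}

A \emph{finite embedding problem} over $K$ is a surjection of profinite
groups $\Pi\to\Gamma_K$ with finite kernel. It is \emph{solvable} over
$F$ if $\Gamma_F\to\Gamma_K$ lifts to a continuous homomorphism
$\Gamma_F\to\Pi$. Its \emph{index} over $F$ is the greatest common
divisor of the degrees of the finite extensions of $F$ over which it is
solvable.

\begin{thm}\label{embThm}
Let $Y$ be a homogeneous space of a connected linear algebraic group
over $K$. There is a finite embedding problem over $K$ whose index over
every field extension $F/K$ equals $\ind(Y_F)$.
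\end{thm}

\begin{proof}
Put $\Gamma=\Gamma_{K(Y)}$, and let $\Theta$ be the disjoint union of
the finite quotients of $\Gamma$. The group $\Gamma$ acts on the field
$\bK(t_\theta\mid\theta\in\Theta)$, through $\Gamma_K$ on the
coefficients and by permuting the variables. The action is faithful and
has open stabilizers. So this field is Galois with group $\Gamma$ over
the fixed field $E$, and we get a homomorphism $\Gamma_E\to\Gamma$ over
$\Gamma_K$. By Theorem~\ref{indThm} we have $\ind(Y_E)=1$. Hence there
is a finite $\Gamma$-stable subset $\Theta_0\subset\Theta$ such that $Y$
has index one over
$$
E_0=\bK(t_\theta\mid\theta\in\Theta_0)^\Gamma.
$$
Let $\Pi$ be the image of $\Gamma$ in
$\Gamma_K\times\mathrm{Sym}(\Theta_0)$.

Suppose that $\Pi\to\Gamma_K$ is solvable over $F$. Then $\Gamma_F$ acts
on $\bF(t_\theta\mid\theta\in\Theta_0)$, and the fixed field contains
$E_0$. By Hilbert's Theorem~90 this fixed field is purely transcendental
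over $F$. Hence $\ind(Y_F)=1$.

Suppose that $Y(F)\neq\emptyset$. As $Y$ is smooth, $F(Y)$ embeds into
$F'=F((t_1))\cdots((t_r))$, where $r=\dim Y$. The projection
$\Gamma_{F'}\to\Gamma_F$ has a section. Composing it with
$\Gamma_{F'}\to\Gamma\to\Pi$ we obtain a solution over $F$.

Applying these two statements to the finite extensions of $F$ proves the
theorem.
\end{proof}

\begin{ntt}[\bf A presentation of $\HM^1$]
Let now $G$ be a split reductive group over $K$, with split maximal
torus $T$ and $N=N_G(T)$. There are finitely many elementary subgroups
$H\supseteq T$. For each of them put $G_H=N_G(H)$ and $N_H=N\cap G_H$.
\end{ntt}

\begin{cor}\label{presCor}
Let $F/K$ be $p$-special. Then $\HM^1(F,G)$ is the quotient of
$\HM^1(F,N)$ by the equivalence relation generated by the following
identifications: if two elements of $\HM^1(F,N_H)$ have the same image
in $\HM^1(F,G_H)$, then their images in $\HM^1(F,N)$ are identified.
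\end{cor}

\begin{proof}
Identified elements have the same image in $\HM^1(F,G)$. Conversely, let
$P$ be a $G$-torsor over $F$ and $G'=\Aut(P)$. The maximal tori of $G'$
are the $F$-points of $P/N$. Each of them gives an $N$-torsor inducing
$P$, and all such $N$-torsors arise in this way. Conjugate tori give
isomorphic torsors. Let $T_1,T_2$ lie in an elementary subgroup $H'$ of
$G'$. Then $H'$ is an $F$-point of some $P/G_H$, and the pairs
$(H',T_i)$ are $F$-points of $P/N_H$ above it. So the two $N$-torsors
are identified. Now apply Theorem~\ref{chainThm} to $G'$.
\end{proof}

Let $\CM$ be a cycle module over $K$ in the sense of Rost \cite{Ro96}.
We write $\Inv(G,\CM)$ for the group of natural transformations
$\HM^1(-,G)\to\CM(-)$ on field extensions of $K$. By a theorem of Totaro
it is the equivariant cycle cohomology group $\HM^0_G(\pt,\CM)$, see
\cite[Part~I, App.~C]{GMS03} and \cite{Gu07,GiZa12}.

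\begin{cor}\label{invCor}
Assume that $\CM$ takes values in $\zz_{(p)}$-modules. Then restriction
identifies $\Inv(G,\CM)$ with the group of those $a\in\Inv(N,\CM)$ whose
restriction to $N_H$ extends to $G_H$ for every elementary subgroup
$H\supseteq T$.
\end{cor}

\begin{proof}
The condition is clearly necessary. The map $\HM^1(F,N)\to\HM^1(F,G)$ is
surjective for all $F$. So it remains to see that an invariant $a$
satisfying the condition is constant on the fibers of this map. For
$p$-special $F$ this follows from Corollary~\ref{presCor}. In general,
let $F'$ be the fixed field of a Sylow $p$-subgroup of $\Gamma_F$. The
existence of transfers shows that $\CM(F)\to\CM(F')$ is injective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix
\section{Chern numbers}

\noindent
We compute the numbers $\deg(s_as_b)$ used in
Corollary~\ref{KummerCor} and Proposition~\ref{chainedProp}. They do not
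change under field extensions, so we may work with the split groups over
$\CC$. The prime $p$ is odd.

\begin{ntt}[\bf The fixed point formula]
Let $A$ be an elementary abelian $p$-group of order $pq$. Let
$\Sy=\Ch_A(\pt)$ be the symmetric algebra of its character group, which
we write additively. Let $A$ act with finitely many fixed points on a
smooth projective variety $X$ of dimension $n$. Let $\alpha$ be a
polynomial over $\Sy$ in the Chern classes of equivariant bundles. By
the localization theorem \cite[III.3]{tD87} and the self-intersection
formula, the push-forward of $\alpha$ to the point is
\begin{equation}\label{locEq}
\sum_{x\in X^A}\frac{\alpha|_x}{c_n(T_xX)}\ \in\ \Sy.
\end{equation}
It vanishes if $\alpha$ has degree less than $n$. If $\alpha$ has degree
$n$, it is the degree modulo $p$ of the underlying zero-cycle.

Let $1\neq s\in A$. The polynomial $P(t)=\prod_{\chi(s)=1}(t+\chi)$ is
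additive of degree $q$. Put $D=P(1)$ and $v=P(\chi_1)$, where
$\chi_1(s)=\zeta$. Then $v$ is homogeneous of degree $q$. The element
$D$ has constant term $1$, and its other components have degrees $q-p^i$
with $1\leq p^i<q$. Moreover
\begin{equation}\label{DicksonEq}
\prod_{\chi(s)=\zeta^j}(1+\chi)=D+jv,\qquad
\prod_{\chi(s)\neq1}(1+\chi)=D^{p-1}-v^{p-1}.
\end{equation}
\end{ntt}

We shall use the standard subgroup $(\zz/p)^{2j}\subset\PGL_{p^j}$,
which is the image of the extraspecial group of order $p^{2j+1}$ and
exponent $p$. It is its own centralizer, and each of its characters
occurs exactly once in the matrix algebra.

\begin{lem}\label{KummerChern}
For the pair $(X,\EE)$ in the proof of Corollary~\ref{KummerCor} and for
$1\leq j\leq p-2$ we have $\deg(s_{jp}\,s_{n-jp})=1$ in $\FF_p$.
\end{lem}

\begin{proof}
Let $A=(\zz/p)^2\subset\PGL_p$, so that $q=p$. The $A$-stable lines in
the matrix algebra are spanned by invertible matrices. So $X^A$ lies in
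$V$, and it consists of the $p^2-1$ lines representing the elements
$s\neq1$ of $A$. At such a point \eqref{DicksonEq} gives
$c_n(T_sX)=-v^{p-1}$ and
$$
c(U/\EE)=D\cdot\frac{D^{p-1}-v^{p-1}}{D+v}
        =\sum_{i=0}^{p-2}(-v)^iD^{p-1-i}.
$$
Here $D-1$ is homogeneous of degree $p-1$. So for $l\leq p-1$ the only
component of $D^l$ of degree divisible by $p$ is $1$. Hence
$s_{ip}=(-v)^i$ for $i\leq p-2$, and each fixed point contributes $-1$
to \eqref{locEq}.
\end{proof}

From now on $(\Phi,p)$ is a row of \eqref{table} other than $G_2$, and
$G$, $V$, $X$, $\EE$ are as in~\ref{defX}.

\begin{lem}\label{testLem}
There are a finite $p$-group $Q\subset\Aut(\fg)$, a central elementary
abelian subgroup $A\subseteq Q$ of order $pq>p$, and an integer
$m\in\{1,2,p\}$ with the following properties.
\begin{itemize}
\item[(i)] Every element of $G$ which commutes with $Q$ lies in $A$.
\item[(ii)] We have $\fg^A=0$, and every nontrivial character of $A$
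occurs in $\fg$ at least $m$ times.
\item[(iii)] We have $n=m(p-1)q$.
\end{itemize}
\end{lem}

\begin{proof}
We take $Q=A$, except for $E_6$. In type $A_{p^j-1}$ let $A$ be the
standard subgroup and $m=1$.

For $(F_4,3)$, $(E_6,3)$ and $(E_8,5)$ let $A\simeq(\zz/p)^3$ be the
Jordan subgroup of Alekseevskii \cite{Al74}, see also
\cite[Table~1]{CLSS92}. Its normalizer induces $\SL_3(\FF_p)$ on it. Its
centralizer $Q$ equals $A$ for $F_4$ and $E_8$, and for $E_6$ it is a
special group of order $3^6$ with center $A$. Hence $\fg^A=0$, and all
nontrivial characters have the same multiplicity
$m=\dim\fg/(p^3-1)$. This is $2$, $3$ and $2$, respectively.

In the two remaining cases $m=1$. Let $s$ be the automorphism of order
three given by the $\zz/3$-grading
$$
\mathfrak{so}_8=\mathfrak{sl}_3\oplus S^3\CC^3\oplus(S^3\CC^3)^*,
\quad\text{resp.}\quad
\mathfrak{e}_8=\mathfrak{sl}_9\oplus\Lambda^3\CC^9\oplus(\Lambda^3\CC^9)^*.
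$$
The group $G^s$ is connected by Steinberg's theorem
\cite[Thm.~8.1]{St68}; for $D_4$ note that the fundamental group of $G$
has order prime to three. So $G^s=\PGL_3$, resp.\ $\SL_9/\mu_3$. Let $A$
be generated by $s$ and the image $A_0$ of the extraspecial group in
$G^s$. It is elementary abelian of order $3^3$, resp.\ $3^5$. Property
(i) holds because the standard subgroup is its own centralizer. An
element $\neq1$ of $A_0$ has trace $1$ on $S^3\CC^3$, resp.\ trace $3$
on $\Lambda^3\CC^9$. As $10=9+1$ and $84=81+3$, this representation is
the sum of the regular representation of $A_0$ and a trivial one. This
gives (ii).

Property (iii) is read off \eqref{table}.
\end{proof}

\begin{lem}\label{fixLem}
The set $X^A$ is finite and contained in $V$, and $|X^Q|$ is prime to
$p$. Every point of $X^Q$ is of the form $\fg^s$ with $1\neq s\in A$. At
this point the $A$-module $T_xX=\fg/\EE_x$ is the sum of all characters
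$\chi$ with $\chi(s)\neq1$, each taken $m$ times.
\end{lem}

\begin{proof}
The group $A$ normalizes no proper parabolic subalgebra $\mathfrak p$.
Indeed, the trace of the adjoint action on the nilradical would be a
nonzero invariant linear form on $\mathfrak p$, so that
$\mathfrak p^A\neq0$. Twist $G$ and $X$ by the Kummer extension with
group $A$ of the field $\CC((t_1))\cdots((t_r))$, where $r=\rk A$. The
twisted group is anisotropic, since a proper parabolic subgroup would
specialize to one normalized by $A$. A point of $X^A$ gives a rational
point of the twisted variety. So it lies in $V$, by
Lemma~\ref{boundLem}. Its tangent space is a quotient of $\fg$ and has
no invariants. Hence $X^A$ is finite.

The number $|X^Q|=|V^Q|$ is congruent modulo $p$ to the Euler
characteristic of $V$. The latter is the number of fixed points of a
maximal torus, which is $e$.

Let $x\in V^Q$. In every row of \eqref{table} the group
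$\zz\Phi/\zz\Psi$ has a quotient of order $p$. So the $p$-torsion
subgroup of the center of $H_x$ is nontrivial, and $Q$ fixes an element
$s\neq1$ of it. By Lemma~\ref{testLem}(i) we have $s\in A$. Now
$\EE_x\subseteq\fg^s$, while $\dim\fg/\fg^s\geq m(p-1)q=n$ by (ii) and
(iii). So equality holds, and this gives the remaining claims.
\end{proof}

\begin{prop}\label{ChernProp}
There are integers $0=a_0<a_1<\ldots<a_r=n$ such that
$a_i-a_{i-1}\leq n/p$ and $\deg(s_{a_i}s_{n-a_i})\neq0$ in $\FF_p$ for
all $i$.
\end{prop}

\begin{proof}
Let $\RR$ be the graded $\Sy$-algebra of functions $X^Q\to\Sy$ generated
by the equivariant classes $s_a=c_a(\fg/\EE)$. For a polynomial in these
classes, all points of a $Q$-orbit in $X^A$ give the same term in
\eqref{locEq}, because $A$ is central in $Q$. So only $X^Q$ contributes,
and \eqref{locEq} defines an $\Sy$-linear map $\int\colon\RR\to\Sy$ of
degree $-n$. We have $\int s_n=|X^Q|\neq0$. We write $\equiv$ for
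congruence modulo the ideal of $\RR$ generated by the elements of $\Sy$
of positive degree. In degree $n$ the map $\int$ vanishes on this ideal.

Write $m=\ell m'$, where $\ell\in\{1,p\}$ and $m'\in\{1,2\}$. By
Lemma~\ref{fixLem}, $\Delta=D^\ell$ and $w=v^{\ell(p-1)}$ are functions
on $X^Q$. By \eqref{DicksonEq} they satisfy
$$
\sum_as_a=(\Delta^{p-1}-w)^{m'},\qquad
\Delta\,(\Delta^{p-1}-w)=\prod_\chi(1+\chi)^\ell\in\Sy.
$$
Since $m'$ is prime to $p$, these equations show that $w$ and the
components of $\Delta$ lie in $\RR$. The second equation gives
$\Delta^p\equiv1+w\Delta$. Put $\delta=\ell(q-q/p)$, so that
$n=m'p\delta$, and let $\tau$ be the component of $\Delta$ of degree
$\delta$. As $w$ has degree $p\delta$, we obtain $w\equiv\tau^p$.
Therefore
$$
\sum_as_a\equiv
\begin{cases}
\Delta^{p-1}-\tau^p & \text{if } m'=1,\\
\Delta^{p-2}-\tau^p\Delta^{p-1}+\tau^{2p} & \text{if } m'=2.
\end{cases}
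$$

Consider a product of $i$ components of $\Delta$ of positive degree,
where $1\leq i\leq p-1$. Its degree is at least $i\delta$, with equality
only for $\tau^i$, and it is less than $i\ell q\leq(i+1)\delta$. So for
$l\leq p-1$ the component of $\Delta^l$ of degree $j\delta$ is
$\binom lj\tau^j$. It follows that
$$
s_{j\delta}\equiv\gamma_j\tau^j,\qquad\gamma_j\in\FF_p,\qquad
0\leq j\leq m'p,
$$
where $\gamma_j\neq0$ unless $m'=2$ and $j=p-1$. Hence
$s_{j\delta}s_{n-j\delta}$ is congruent to a nonzero multiple of $s_n$,
unless $m'=2$ and $j=p\pm1$. The remaining multiples of $\delta$ include
$0$ and $n$, and consecutive ones differ by at most $m'\delta=n/p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
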